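\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title[Rectangular diagrams of trivial links]{Rectangular diagrams of trivial links:\\ monotonic simplification in polynomially many moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dynnikov showed that a rectangular diagram of a trivial link can be made trivial by moves that never enlarge it. We prove that at most $(15n)^{10}$ such moves are needed for a diagram of size~$n$. We deduce polynomial bounds for the Birman--Menasco simplification of closed braids and for Legendrian isotopies between fronts of the unknot.
\end{abstract}

\maketitle

\section{Introduction}

All links in this paper lie in~$\mathbb S^3$, and all surfaces and isotopies are piecewise smooth. Rectangular diagrams, also known as grid diagrams or arc-presentations, are drawn on the torus. The \emph{size} of such a diagram is the number of its vertical edges. A \emph{monotonic simplification} is a sequence of exchange moves and destabilizations, that is, of those of Cromwell's moves~\cite{cro} that do not increase the size.

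In~\cite{dyn} Dynnikov proved that every rectangular diagram of a trivial link admits a monotonic simplification to a trivial diagram. His argument, which goes back to Birman and Menasco~\cite{bm} and Cromwell~\cite{cro}, simplifies a spanning disc a little at a time. The disc may be exponentially large, so no polynomial bound on the number of moves results.

In~\cite[Theorem~1.3]{lac} Lackenby showed that a diagram of the unknot of size~$n$ can be made trivial by $O(n^{10})$ moves if stabilizations are allowed. In his sequence the size may grow to $2n+|k|+1$, where $k$ is the writhe of the diagram, and he points out that the simplification is not monotonic. He needs no stabilizations to separate a split link~\cite[Theorem~1.4]{lac}, and he has since bounded the number of Reidemeister moves polynomially for each link type~\cite{lac26}. Monotonic simplification has been studied further in~\cite{crs,hk}. To our knowledge, it has remained open whether it can always be done in polynomially many moves.

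Our main result, Theorem~\ref{main}, says that it can. The exponent is the same as Lackenby's, and we do not expect it to be optimal. The absence of stabilizations matters because they change the closed braid and the Legendrian link defined by the diagram. We obtain polynomial versions of the Birman--Menasco theorem on closed braids representing trivial links~\cite{bm} and of the Eliashberg--Fraser classification of Legendrian unknots~\cite{ef}.

The plan of the proof is that of~\cite{lac}: a smallest spanning disc has at most exponential size and contains no large flat region, so it can be simplified in many parallel places at once. We carry this out for the rectangular diagrams of surfaces of Dynnikov and Prasolov~\cite{dp17,dp21,dp20}, which can span the given diagram without any change of it. Both properties of a smallest disc are derived from one fact, the vanishing of a homology group.

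Section~\ref{prelim} contains the definitions and the statement of the main theorem. Sections~\ref{standard}--\ref{flat} deal with smallest spanning discs. The theorem is proved in Section~\ref{removing}, and the two applications are given in Section~\ref{appl}.

\section{Preliminaries. Rectangular diagrams of links and of discs}\label{prelim}

Let $\mathbb T^2=\mathbb S^1\times\mathbb S^1$ have coordinates $(\theta,\varphi)$, with $\theta$ growing to the right and $\varphi$ upward. The circles $\theta=\mathrm{const}$ are \emph{meridians}, and the circles $\varphi=\mathrm{const}$ are \emph{longitudes}. We often name them by their coordinate. The positively oriented arc of~$\mathbb S^1$ from $x$ to $y\ne x$ is denoted by~$[x;y]$.

\begin{defi}
\emph{A rectangular diagram of a link} is a non-empty finite set $R\subset\mathbb T^2$ that meets each meridian and each longitude in zero or two points. These points are \emph{vertices}, these pairs are vertical and horizontal \emph{edges}, and the meridians and longitudes containing them are \emph{levels} of~$R$. Diagrams related by orientation preserving reparametrizations of the two circles are not distinguished.

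\emph{An exchange move} transposes two neighboring vertical edges whose vertices lie on four distinct longitudes and are not interleaved, or does the same to two horizontal edges. \emph{A destabilization} applies when exactly three corners of a rectangle bounded by neighboring levels are vertices, and replaces them by the fourth corner. A diagram is \emph{trivial} if each of its components lies on two neighboring meridians and two neighboring longitudes.
\end{defi}

Suppose that two neighboring vertical edges of a diagram of size~$n$ are joined by a horizontal edge~$e$, and that their component has more than four vertices. Then $e$ can be exchanged with any neighbor that shares no meridian with it. We can thus move $e$ upward as far as possible and then destabilize. This takes fewer than $n$ moves, deletes~$e$, and identifies the two meridians. We call this operation \emph{a merging}.

A \emph{rectangle} is a set $[\theta_1;\theta_2]\times[\varphi_1;\varphi_2]$, and the factors are its \emph{$\theta$-range} and \emph{$\varphi$-range}. Two rectangles are \emph{compatible} if any corner of one that lies in the other is a corner of both, at which they occupy opposite quadrants. If compatible rectangles share a point other than a corner, then they \emph{cross}: the $\theta$-range of one of them, called \emph{narrower}, lies in the interior of the $\theta$-range of the other, and the reverse holds for the $\varphi$-ranges.

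\begin{defi}[\cite{dp17}]
\emph{A rectangular diagram of a surface} is a finite set~$\Pi$ of pairwise compatible rectangles with at most two free corners on each meridian and each longitude. Here a corner is \emph{free} if it belongs to just one rectangle. The set of free corners is denoted by~$\partial\Pi$.
\end{defi}

The meridians and longitudes containing sides of the rectangles are the \emph{levels} of~$\Pi$. The sides lying on a level cover either all of it or an arc between two free corners. The level is called \emph{interior} or \emph{boundary}, respectively, and the number of these sides is its \emph{valence}. Successive rectangles along a level lie on opposite sides of it, so interior levels have even valence.

We regard $\Pi$ as a cell complex in which the levels are the $0$-cells, each corner is a $1$-cell joining its two levels, and each rectangle is a square $2$-cell. This complex is a compact surface. To embed it, write
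$$\mathbb S^3=V_0\cup\bigl(\mathbb T^2\times[0;1]\bigr)\cup V_1,$$
where $V_0$ and $V_1$ are solid tori whose meridional discs are bounded by the longitudes of $\mathbb T^2\times\{0\}$ and by the meridians of $\mathbb T^2\times\{1\}$, respectively. The \emph{tile} of a rectangle is the closure of the graph of the bounded harmonic function on it that equals $1$ on the vertical sides and $0$ on the horizontal ones. The surface~$\widehat\Pi$ is the union of all the tiles and of the meridional discs bounded by the interior levels. It is embedded and homeomorphic to the complex~$\Pi$, and if two rectangles cross, the tile of the narrower one passes above the other; see~\cite{dp17}, where each meridional disc is shrunk to a point.

Given a diagram of a link~$R$, choose for every edge one of the two arcs of its level joining its vertices. The link represented by~$R$ consists of the segments $\{v\}\times[0;1]$, $v\in R$, the vertical arcs placed in $\mathbb T^2\times\{1\}$, and the horizontal arcs placed in $\mathbb T^2\times\{0\}$. Its isotopy class does not depend on the choice of the arcs.

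\begin{defi}
We say that $\Pi$ \emph{spans}~$R$ if $\partial\Pi=R$ and every component of~$\Pi$ is a disc. The \emph{weight} $w(\Pi)$ is the number of interior levels.
\end{defi}

Let $\Pi$ span a diagram of size~$n$ with $\mu$ components. Computing the Euler characteristic shows that the number of rectangles is
$$|\Pi|=n+w(\Pi)-\mu.$$
So, to minimize the weight is the same as to minimize~$|\Pi|$. The same computation shows that the valences~$d$ in any disc made of squares satisfy
\begin{equation}\label{euler}
\sum_{\text{interior}}(4-d)+\sum_{\text{boundary}}(2-d)=4.
\end{equation}

\begin{prop}\label{exists}
Every rectangular diagram of a trivial link is spanned by some~$\Pi$.
\end{prop}

\begin{proof}
It is shown in~\cite[Section~2]{dp17} that a surface bounded by the link of~$R$ is isotopic, relative to the link, to the surface of a rectangular diagram if and only if both Thurston--Bennequin numbers of each component of~$R$, taken relative to the surface, are non-positive. For a union of disjoint discs these are Thurston--Bennequin numbers of Legendrian unknots, which are negative~\cite{ben}.
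\end{proof}

\begin{theo}\label{main}
Any rectangular diagram of size~$n$ representing a trivial link can be transformed into a trivial diagram by at most $(15n)^{10}$ exchange moves and destabilizations.
\end{theo}

The proof is completed in Section~\ref{removing}. Until then $R$ is a diagram of a trivial link, $n\geqslant2$ is its size, and
$$T=16n^2.$$

\section{Standard surfaces}\label{standard}

To use cut-and-paste arguments we need a wider class of surfaces.

\begin{defi}
\emph{A standard surface} is a union~$F$ of disjoint embedded discs such that:
\begin{enumerate}
\item $\partial F$ is the link of~$R$ for some choice of the arcs;
\item $F\cap(V_0\cup V_1)$ consists of these arcs and of finitely many meridional discs;
\item near each segment $\{v\}\times[0;1]$, $v\in R$, the surface is a helicoid making a quarter of a turn from the chosen horizontal arc to the chosen vertical one.
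\end{enumerate}
The number of the meridional discs is the \emph{weight} of~$F$.
\end{defi}

If $\Pi$ spans~$R$, then, up to a small isotopy, $\widehat\Pi$ is a standard surface of weight~$w(\Pi)$. The converse is an instance of Kneser--Haken normalization. The connection of rectangular diagrams with normal surfaces is noted in~\cite{dp17}.

\begin{lemm}\label{normalize}
If there is a standard surface of weight~$w$, then $R$ is spanned by a diagram of weight at most~$w$.
\end{lemm}

\begin{proof}
Let $F$ be such a surface. In this proof, levels are the levels of~$R$ and the boundaries of the meridional discs of~$F$. Choose a finite grid of meridians and longitudes that contains no level and has a line between any two levels of the same direction. It cuts $\mathbb T^2\times[0;1]$ into boxes. Their side faces will be called \emph{walls}, and their edges over the nodes of the grid \emph{posts}. We take the grid so fine that each box containing a segment $\{v\}\times[0;1]$, $v\in R$, meets~$F$ in the helicoid only. These boxes are \emph{special}. In each of them $F$ meets just one post, at one point.

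Keeping $\partial F$ and the part of~$F$ in the special boxes fixed, and allowing meridional discs to be discarded, minimize first the number of points of~$F$ on the posts and then the number of components of its intersections with the walls. Then $F$ meets no wall in a closed curve, and its components in each box, which we call \emph{pieces}, are discs. Indeed, otherwise we could compress~$F$ and discard the resulting sphere. Moreover, no piece meets a post twice, since otherwise an isotopy would remove two points from this post. These operations do not affect the special boxes.

In a non-special box, the top face contains at most one arc of~$F$, which runs along a meridian, and the bottom face contains at most one, which runs along a longitude. Let $C$ be the set of posts met by a piece, viewed as a set of corners of the base of the box. The piece has an even number of points on the boundary of each wall. This leaves four possibilities:
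\begin{enumerate}
\item the piece contains neither arc, and $C$ consists of all four corners;
\item it contains the top arc only, and $C$ is a vertical side of the base;
\item it contains the bottom arc only, and $C$ is a horizontal side;
\item it contains both arcs, and $C$ is a diagonal.
\end{enumerate}

Let $\Gamma$ be the graph whose vertices are the points of~$F$ on the posts and whose edges are the arcs of~$F$ in the walls joining two such points. By the list above, if one end of an edge of~$\Gamma$ has an edge in a given perpendicular direction, then so does the other end, and the three edges are sides of a piece of the first kind. Hence each component of~$\Gamma$ develops onto a product of two intervals of integers.

Both intervals are finite. Otherwise the adjacent pieces would form a torus, or an annulus capped by two meridional discs, whereas $F$ has no closed components. Thus a maximal horizontal path in~$\Gamma$ extends to a simple arc in an annulus $(\text{longitude})\times[0;1]$ with both ends on the top. Such an arc makes less than a full turn. The same holds for vertical paths and the bottom. So, each component of~$\Gamma$ defines a rectangle with sides on levels. Let $\Pi$ be the set of these rectangles.

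Each corner of a rectangle comes from a special box or from a piece of the fourth kind. In the first case it is a vertex of~$R$ and lies in no other rectangle. In the second case two rectangles occupy opposite quadrants at it. No third rectangle contains it, because another piece in the same box would be of the first kind and would separate the top from the bottom. Therefore the rectangles are compatible and $\partial\Pi=R$. They are attached to one another in the same way as the corresponding parts of~$F$, so $\Pi$ is homeomorphic to~$F$. Its interior levels bound the meridional discs of~$F$.
\end{proof}

\begin{lemm}\label{nothin}
Let $\Pi$ be a diagram of least weight spanning~$R$. Then every rectangle of~$\Pi$ meets a meridian and a longitude that are levels of~$R$.
\end{lemm}

\begin{proof}
Suppose that some rectangles meet no meridian of~$R$, and let $r$ be one of least width. Take a longitude~$\ell$ through~$r$ that is not a level. Any other rectangle meeting $\ell\cap r$ crosses~$r$ and is wider. So, no level passes between the vertical sides of~$r$, and the part of $\ell\times[0;1]$ above the tile of~$r$ is a disc with interior disjoint from~$\widehat\Pi$. Push the tile along this disc into~$V_1$. This joins two meridional discs into a boundary-parallel disc, which we then push out of~$V_1$. We obtain a standard surface of smaller weight, contrary to Lemma~\ref{normalize}. Longitudes are treated in the same way.
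\end{proof}

\section{Parallel rectangles}\label{parallel}

Let $\Pi$ be a diagram of least weight spanning~$R$. On each side of every level of~$R$ draw a parallel \emph{test line}, so close that no other level of~$\Pi$ is on or between the two lines. The $2n$ test meridians and $2n$ test longitudes cut each factor~$\mathbb S^1$ into \emph{gaps} and cut the torus into \emph{fields}. If a gap contains more than one level, then all its levels are interior. By Lemma~\ref{nothin}, every rectangle meets test lines of both directions. In particular, at each of its corners it fills a whole quadrant of the field.

\begin{defi}
The \emph{type} of a rectangle is the set of test lines that meet it. We call $\Pi$ \emph{optimal} if it has the least weight and, subject to this, maximizes $\sum_\tau a_\tau^2$, where $a_\tau$ is the number of rectangles of type~$\tau$.
\end{defi}

Test lines are labeled by the levels of~$R$ and their sides, so types can be compared for different~$\Pi$. Optimal diagrams exist by Proposition~\ref{exists}.

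\begin{lemm}\label{types}
At most $T$ types occur in~$\Pi$.
\end{lemm}

\begin{proof}
Write a type as $(A,B)$, with $A$ consisting of meridians and $B$ of longitudes. A family of non-empty subsets of a $k$-element set, any two of which are nested or disjoint, has fewer than $2k$ members. For the rectangles meeting one test meridian the sets~$B$ form such a family, so there are fewer than $4n$ of them. Let $M_B$ be the union of the sets~$A$ that occur with a given~$B$. We have shown that $\sum_B|M_B|\leqslant8n^2$. These sets~$A$ are also nested or disjoint, so their number is less than $2|M_B|$.
\end{proof}

Put $\varepsilon(q)=1$ if $q$ is a lower left or an upper right corner of a rectangle of~$\Pi$, and $\varepsilon(q)=-1$ for the other corners.

\begin{defi}
Two levels are \emph{parallel} if they lie in the same gap. Two corners are \emph{parallel} if they lie in the same field and have the same~$\varepsilon$. Two rectangles are \emph{parallel} if they have the same type.
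\end{defi}

Distinct parallel rectangles cross, and their corresponding corners are parallel. Distinct parallel corners are not free, and neither lies in a closed quadrant occupied at the other. Hence they differ in both coordinates, and the segment joining them in the field has slope of sign~$-\varepsilon$. Thus every class of parallel cells is linearly ordered: rectangles by width, corners by~$\theta$, and levels by their position in the gap.

\begin{lemm}\label{consec}
If two parallel cells are consecutive in their class, then so are their corresponding faces.
\end{lemm}

\begin{proof}
Let $q,q'$ be parallel corners. By symmetry, assume that $\varepsilon=1$ and that $q'$ is to the right of and below~$q$. Suppose that a meridian~$m$ between them is a level. It is interior, so it is covered by sides of rectangles. At the top of the field, $m$ runs through the upper right rectangle at~$q$. The rectangle adjacent to~$m$ there must cross this one, so it lies to the right of~$m$. At the bottom of the field, $m$ runs through the lower left rectangle at~$q'$, and the adjacent rectangle lies to the left. Hence $m$ has a corner with $\varepsilon=1$ in the field, and $q,q'$ are not consecutive. The same argument applies to longitudes.

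Now let $r,r'$ be parallel rectangles, and let a parallel corner lie between two of their corresponding corners. The rectangle in the same quadrant at this corner crosses both $r$ and~$r'$, and it is narrower than one of them and wider than the other. So it is parallel to them and lies between them.
\end{proof}

A \emph{coorientation} of a component of~$\Pi$ is a function $s=\pm1$ on its levels such that $s(m)s(\ell)=-\varepsilon(q)$ at each corner $q=m\cap\ell$. The product of the signs $-\varepsilon$ around a rectangle is~$1$, so each disc has exactly two coorientations. Shifting every level slightly in the direction given by~$s$ produces a copy of the disc whose rectangles are compatible with those of~$\Pi$. Its surface is a push-off to one side of~$\widehat\Pi$.

Let $\widetilde\Pi$ be the complex of pairs $(x,s)$, where $x$ is a cell and $s$ is a coorientation of its component. It consists of two copies of each disc, which we identify with the two sides of this disc in~$\mathbb S^3$. Let $P$ be the set of pairs $(x,s)$ for which there is a next parallel cell~$x'$ in the direction in which $s$ shifts~$x$. Let $s'$ be the coorientation shifting~$x'$ in that same direction, and put
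$$\sigma(x,s)=(x',s'),\qquad\iota(x,s)=(x',-s').$$
By Lemma~\ref{consec}, $P$ is a subcomplex of~$\widetilde\Pi$, the map $\sigma:P\to\widetilde\Pi$ is an embedding of complexes, and $\iota$ is a free involution of~$P$. All levels in~$P$ are interior.

Let $C(\Pi)$ be the free abelian group on the cells of~$\Pi$, with the following differential. For a rectangle~$r$, the chain $\delta r$ is the sum of its two lower corners minus the sum of its two upper corners. For a corner $q=m\cap\ell$ put $\delta q=m+\varepsilon(q)\ell$. After the levels $m,\ell$ and the corners~$q$ are multiplied by $s(m)$, $s(\ell)$, and $s(m)$, respectively, this becomes the ordinary cellular chain complex. In particular, $\delta$ is injective on~$C_2(\Pi)$. Note that a non-free corner has opposite coefficients in its two rectangles. Identifying parallel cells gives a quotient complex, which we denote by~$Y$.

The next statement is the main step of the proof. The exchange of discs used in it is familiar from normal surface theory, where it serves to characterize vertex discs~\cite{jt}.

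\begin{prop}\label{key}
If $\Pi$ is optimal, then every component of~$P$ is simply connected, and $\delta:Y_2\to Y_1$ is injective.
\end{prop}

\begin{proof}
Two consecutive levels bound a cylinder in $V_0$ or~$V_1$. Two consecutive corners $q,q'$ bound a band $[q,q']\times[0;1]$, where $[q,q']$ is the segment in their field. The interiors of these cylinders and bands miss~$\widehat\Pi$. Indeed, no level separates $q$ from~$q'$, so a rectangle containing an inner point of $[q,q']$ would occupy a forbidden quadrant at~$q$. After thickening the bands we obtain an embedded interval bundle. It meets~$\widehat\Pi$ only at the ends of its fibers, and joins a regular neighborhood of the $1$-skeleton of~$P$ to itself according to~$\iota$.

\medskip\noindent\emph{Step 1}: No component of~$P$ is preserved by~$\iota$.

Otherwise the bundle would be non-trivial over a simple closed path in the $1$-skeleton of~$P/\iota$. We would get a M\"obius band meeting~$\widehat\Pi$ along its boundary only. Together with a subdisc of~$\widehat\Pi$ it would form a projective plane embedded in~$\mathbb S^3$, which is impossible.

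\medskip
Now let $c$ be a simple closed path in the $1$-skeleton of a component~$Q$ of~$P$, and let $c'=\iota(c)$. By Step~1 these paths are disjoint in~$\widetilde\Pi$. They bound discs $E$ and~$E'$ in~$\widetilde\Pi$, which we also view as sets of rectangles. Let $k$ be the number of levels on~$c$, and let $i$ and $i'$ be the numbers of levels in the interiors of $E$ and~$E'$.

\medskip\noindent\emph{Step 2}: We have $i=i'$, and $E$ and $E'$ occupy the same quadrants at corresponding corners of $c$ and~$c'$.

Let $\gamma$ be one of the two boundary curves of a regular neighborhood in~$\widehat\Pi$ of the union of the segments and meridional discs that make up~$c$. The bundle provides an annulus $A\subset\mathbb T^2\times(0;1)$ joining~$\gamma$ to a similar curve~$\gamma'$ for~$c'$. Let $G,G'\subset\widehat\Pi$ be the discs bounded by $\gamma,\gamma'$.

Suppose that $G'$ contains more meridional discs than~$G$. Replace $G'$ by the union of~$A$ and a copy of~$G$ pushed off to the side on which $A$ is attached to~$\gamma$. The new surface is embedded. Indeed, the copy misses~$\widehat\Pi$, and it could cut~$A$ only if the other end of~$A$ were attached to the same side of~$G$, which would give $G'\subset G$. We have obtained a standard surface of smaller weight, contrary to Lemma~\ref{normalize}. By symmetry, $G$ and $G'$ contain equally many meridional discs.

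The inner and outer curves for~$c$ enclose $i$ and $i+k$ meridional discs, and those for~$c'$ enclose $i'$ and $i'+k$. Therefore the inner curve is joined to the inner one, and $i=i'$. This means that $E$ and $E'$ leave each band on the same side, which is the claim about quadrants.

\medskip\noindent\emph{Step 3}: The discs $E$ and $E'$ have equally many rectangles of each type.

Delete the rectangles of~$E'$ from~$\Pi$, and add a copy of~$E$ shifted slightly according to its coorientation. Then continue to shift each level of the copy of~$c$ until it reaches the corresponding level of~$c'$. No level of~$\Pi$ is in the way. A level of the copy could be in the way only if $c'$ met~$E$ in~$\widetilde\Pi$. But then $c'$ would lie in the interior of~$E$, and $i>i'$.

Before the levels meet, all the rectangles are compatible. When they meet, a corner can enter another rectangle only at a point of a level of~$c'$ that is covered by sides from both families. By Step~2, the copy of~$E$ covers exactly the arc of this level that was covered by~$E'$. So the point is a corner of~$c'$, and the two rectangles occupy opposite quadrants there.

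We have obtained a rectangular diagram of a surface whose complex is~$\Pi$ with $E'$ replaced by~$E$. It spans~$R$ and has the same weight as~$\Pi$. The vector $a=(a_\tau)$ is replaced by $a+d$, where $d$ is the difference of the type counts of $E$ and~$E'$. Exchanging the roles of $E$ and~$E'$ gives $a-d$. Since $|a\pm d|\leqslant|a|$ by optimality, we have $d=0$.

\medskip\noindent\emph{Step 4}: End of the proof.

The kernel~$K$ of the projection $C(\Pi)\to Y$ has a basis formed by the differences of consecutive parallel cells. By Step~1, the map $(x,s)\mapsto x'-x$ is an isomorphism of chain complexes
$$\bigoplus_j C(Q_j)\to K,$$
where $Q_j$ runs over one component of~$P$ from each pair interchanged by~$\iota$. We take $Q$ to be one of these.

Let $e$ and $e'$ be the sums of the rectangles of $E$ and~$E'$. By Step~3 we have $e'-e\in K$. By Step~2, the chain $\delta(e'-e)$ is the image of $\delta e\in C_1(Q)$. Hence $\delta e=\delta g$ for some $g\in C_2(Q)$. Since $\delta$ is injective on the $2$-chains of a disc, $g=e$, and so $E\subset Q$. As $c$ was arbitrary, $Q$ is simply connected.

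Thus $H_1(K)=0$. The exact sequence $H_2(C(\Pi))\to H_2(Y)\to H_1(K)$ now gives $H_2(Y)=0$.
\end{proof}

The size of~$\Pi$ can now be estimated as for vertex surfaces in~\cite{hlp}.

\begin{lemm}\label{exp}
If $\Pi$ is optimal, then $\ln|\Pi|\leqslant T$.
\end{lemm}

\begin{proof}
The vector $a=(a_\tau)\in Y_2$ satisfies $\delta a=b$, where $b$ is a signed sum of the $2n$ free corners. The matrix of~$\delta$ is integral, and its columns are independent and have Euclidean norm at most~$2$. There are at most $T$ of them. Apply Cramer's rule and Hadamard's inequality to a non-singular square submatrix with the same number of columns. This gives $a_\tau\leqslant2^{T-1}\sqrt{2n}$. So $|\Pi|\leqslant T^22^{T-1}$, which is less than $\exp T$ because $T\geqslant64$.
\end{proof}

\section{Flat patches}\label{flat}

In this section $\Pi$ is optimal.

\begin{defi}
Let $Z$ be a finite union of unit lattice squares in~$\mathbb R^2$ that is connected through their sides. A \emph{patch} is a cellular map $F:Z\to\widetilde\Pi$ that takes each square isomorphically onto a $2$-cell and takes any two squares with a common side to different $2$-cells. Two patches on~$Z$ are \emph{parallel} if they take each square to parallel rectangles and each side of it to corresponding corners of these rectangles.
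\end{defi}

A patch is determined by its restriction to any one square. If $F(Z)\subset P$, then $\sigma\circ F$ is a patch parallel to~$F$. Apply~$\sigma$ as long as possible and denote the result by~$F^+$. The image of~$F^+$ contains a \emph{terminal} $2$-cell, by which we mean one that is not in~$P$. There are two terminal $2$-cells of each type. So, there are at most $16T$ isomorphisms of a unit square onto a terminal $2$-cell.

The following is our counterpart of the bound on Euclidean regions in~\cite{lac}.

\begin{prop}\label{noflat}
There is no patch defined on a square of side $1000T$.
\end{prop}

\begin{proof}
Suppose that $F$ is such a patch. We will construct a non-zero cycle in~$Y_2$.

\medskip\noindent\emph{Step 1}: Find a period.

Let $G$ be a patch on a square of side $L=729T$. Suppose that the unit squares along the boundary go to~$P$. They then go to one component~$Q$. The sum of the images of all the unit squares is a chain with non-negative coefficients whose differential is a cycle in~$Q$. Since $Q$ is simply connected and $\delta$ is injective on the $2$-chains of a disc, this chain is supported in~$Q$. So the whole image of~$G$ lies in~$P$.

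It follows that, for any~$G$, the patch $G^+$ takes some boundary square to a terminal $2$-cell. There are thus at most $4L\cdot16T=(216T)^2$ possibilities for~$G^+$. Apply this to the restrictions of~$F$ to the $(216T+1)^2$ squares $y+[0;L]^2$, where $y\in\{0,\ldots,216T\}^2$. We find a square~$W$ of side~$L$ and a vector $u\ne0$, with coordinates at most $216T$ in absolute value, such that the restrictions of~$F$ to $W$ and to $W+u$ are parallel.

\medskip\noindent\emph{Step 2}: Find a second, independent translation.

After a symmetry of the lattice we may assume that $W=[0;L]^2$ and $u=g\cdot(a,b)$, where $g\geqslant1$ and $a\geqslant b\geqslant0$ are coprime. Put $l=a+b$. Choose a sequence of unit squares $S_0=[0;1]^2,S_1,\ldots,S_{2gl}$, each adjacent to the previous one on the right or on the top, such that $S_{j+l}=S_j+(a,b)$.

For each $y\in\{0,\ldots,a-1\}\times\{0,\ldots,64T\}$, the staircase $\bigcup_j(y+S_j)$ lies in~$W$. Let $F_y$ be the restriction of~$F$ to it. Pick $j$ such that $F_y^+$ takes $y+S_j$ to a terminal $2$-cell, and record:
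\begin{enumerate}
\item the residue of $j$ modulo~$l$;
\item the isomorphism of this square onto the terminal $2$-cell;
\item whether $j\leqslant gl$.
\end{enumerate}
There are at most $32lT\leqslant64aT$ records, so two distinct points $y,y'$ have the same record.

Take in each of the two staircases the part that starts at the chosen square and goes $gl$ steps forward if $j\leqslant gl$, and backward otherwise. These parts have the form $S$ and $S+v$, where $v\equiv y'-y$ modulo $\mathbb Z\cdot(a,b)$. The patches $F_y^+$ and $F_{y'}^+$ agree on them up to the translation by~$v$, since they agree on one square. So the restrictions of~$F$ to $S$ and to $S+v$ are parallel. The vector $y'-y$ is not a multiple of the primitive vector $(a,b)$, whence $\det(u,v)\ne0$.

\medskip\noindent\emph{Step 3}: Construct the cycle.

The lower left corners of the squares of~$S$ lie on a lattice path $\alpha\subset S$ from a point~$p$ to $p+u$. Let $\beta\subset W$ be a lattice path from $p$ to $p+v$. Form the closed path
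$$\omega=\alpha\cdot(\beta+u)\cdot(\alpha+v)^{-1}\cdot\beta^{-1}.$$
Let $c_x$ be its winding number around the unit square~$x$, and put $z=\sum_xc_x[F(x)]\in Y_2$, where the brackets denote the parallelism class. The sum of the coefficients of~$z$ is the signed area enclosed by~$\omega$, which equals $\det(u,v)$. So $z\ne0$.

For an oriented unit segment~$e$, let $\langle e\rangle$ be the class $[F(e)]$ taken with the coefficient that $F(e)$ has in $\delta F(x)$, where $x$ is the square to the left of~$e$. Equivalently, we can use minus the coefficient for the square to the right. Then $\delta z$ is the sum of $\langle e\rangle$ along~$\omega$. By Step~2 the terms from $\alpha$ and $\alpha+v$ cancel, and by Step~1 so do the terms from $\beta$ and $\beta+u$. Thus $\delta z=0$, which contradicts Proposition~\ref{key}.
\end{proof}

Call two interior levels of valence two \emph{similar} if they are parallel and the rectangles adjacent to them on each side are parallel. Put
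$$\Lambda=2\cdot10^7\,T^3.$$

\begin{lemm}\label{many}
If $|\Pi|>\Lambda$, then $\Pi$ has at least $|\Pi|/\Lambda$ pairwise similar levels.
\end{lemm}

\begin{proof}
Let $p$ be the number of interior levels of valence two. Call a level \emph{singular} unless it is interior and has valence four. There are $2n$ boundary levels, so the negative terms in~\eqref{euler}, summed over all the discs, have total absolute value at most $2p+2n$. Since $d\leqslant3(d-4)$ for $d\geqslant6$, the sum of the valences of the singular levels is at most
$$2p+4n+3(2p+2n)=8p+10n.$$

A patch on a square extends to the next concentric square unless some lattice point on its boundary goes to a singular level. Start with any rectangle~$r$ and extend until this happens. By Proposition~\ref{noflat} the side is then less than $1000T$. So there is a patch on an $a\times b$ rectangle, with $a,b\leqslant500T$, that takes one corner point to a singular level and the unit square at the opposite corner to~$r$. The rectangle~$r$ is determined by this level, the rectangle of the patch adjacent to it, and the two side lengths. Hence
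$$|\Pi|\leqslant(8p+10n)(500T)^2.$$

If both rectangles at a cooriented level of valence two belong to~$P$, then $\sigma$ takes this level to a similar one. So every similarity class contains a level of a terminal $2$-cell, and there are at most $8T$ classes. If the largest one has $m$ elements, then
$$|\Pi|\leqslant(64Tm+10n)(500T)^2\leqslant\Lambda\max(m,1),$$
and the claim follows.
\end{proof}

\section{Removing rectangles}\label{removing}

Let $\Pi$ be any diagram spanning~$R$. Let $\theta_2$ be an interior meridian of valence two, with adjacent rectangles
$$r_1=[\theta_1;\theta_2]\times[\varphi_1;\varphi_2],\qquad r_2=[\theta_2;\theta_3]\times[\varphi_2;\varphi_1].$$
Since they are compatible and do not form a sphere, $\theta_1,\theta_2,\theta_3$ are distinct and follow in this cyclic order. Put $I=[\theta_1;\theta_2)$ and $J=(\theta_2;\theta_3]$.

\begin{defi}
The \emph{collapse} of the level~$\theta_2$ consists in deleting $r_1$ and~$r_2$, transposing the arcs $I$ and~$J$ together with the levels in them, and identifying the meridians $\theta_3$ and~$\theta_1$, which have become neighbors. The collapse of a longitude is defined symmetrically.
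\end{defi}

Away from the boundary this is an exchange move followed by a wrinkle reduction in the sense of~\cite{dp21,dp20}. We also need it at the boundary, so we check its properties directly.

\begin{lemm}\label{collapse}
\emph{(i)} If at least one of the levels $\theta_1,\theta_3$ is interior, then the collapsed diagram spans a diagram obtained from~$R$ by at most $n^2/4$ exchange moves.

\emph{(ii)} Suppose that the corners $(\theta_1,\varphi_i)$ and $(\theta_3,\varphi_i)$ are both free for exactly one $i\in\{1,2\}$. Then the same holds with an additional merging.
\end{lemm}

\begin{proof}
The corners of~$\Pi$ with $\theta\in I$ have $\varphi\in[\varphi_2;\varphi_1]$, and those with $\theta\in J$ have $\varphi\in[\varphi_1;\varphi_2]$. The values $\varphi_1,\varphi_2$ occur here only for $\theta=\theta_1,\theta_3$. So each vertical edge of~$R$ in~$I$ can be exchanged with each one in~$J$, except possibly for the pair $\theta_1,\theta_3$, which need not be exchanged. This takes at most $n^2/4$ moves. In case~(ii) the edges on $\theta_1$ and~$\theta_3$ become neighbors sharing exactly one longitude, and they can be merged.

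Let $r$ be a remaining rectangle. Suppose first that its $\varphi$-range lies in $[\varphi_2;\varphi_1]$. Then $r$ has no side in~$J$. The only corners in this band with $\theta\in J$ are the two corners $(\theta_3,\varphi_i)$, and they are identified with $(\theta_1,\varphi_i)$. The cyclic order of the meridians outside~$J$ is preserved. Hence, after the collapse, $r$ still contains no corners but its own. The case of the band $[\varphi_1;\varphi_2]$ is symmetric. In any other case the $\varphi$-range of~$r$ contains $\varphi_1$ or $\varphi_2$ in its interior. The $\theta$-range then lies in one of the three open arcs bounded by $\theta_1,\theta_2,\theta_3$, and this arc is moved as a whole, with the same conclusion. Finally, the remaining rectangles at $(\theta_1,\varphi_i)$ and at $(\theta_3,\varphi_i)$ occupy opposite quadrants, because $r_1$ and $r_2$ do. Thus compatibility is preserved.

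In the cell complex, $r_1\cup r_2$ is a quadrilateral with successive $0$-cells $\theta_1,\varphi_1,\theta_3,\varphi_2$. The collapse flattens it by bringing $\theta_1$ and $\theta_3$ together. In case~(ii) it also discards the level~$\varphi_i$, which is left with no rectangles. In both cases a disc remains a disc.
\end{proof}

\begin{lemm}\label{fast}
Suppose that $\Pi$ is optimal and has $m\geqslant2$ pairwise similar levels. Then at most $n^2/4$ exchange moves transform~$R$ into a diagram that is spanned by a diagram with $|\Pi|-2m$ rectangles.
\end{lemm}

\begin{proof}
We may assume that the levels are meridians $v_1<\ldots<v_m$, ordered within their gap. Let $[a_j;v_j]$ and $[v_j;b_j]$ be the $\theta$-ranges of the adjacent rectangles. Since parallel rectangles cross, we have $a_m<\ldots<a_1$ within one gap and $b_m<\ldots<b_1$ within one gap. All these levels are interior.

Each of the arcs $[a_1;v_1]$ and $[v_1;b_1]$ contains a level of~$R$ by Lemma~\ref{nothin}. So does $[b_1;a_1]$, since otherwise the collapse of~$v_1$ would reduce the weight without changing the cyclic order of the levels of~$R$. Hence the three gaps are distinct.

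Now collapse $v_1,\ldots,v_m$ in this order. Lemma~\ref{collapse}(i) applies each time. After the collapse of~$v_j$, the arc from $a_{j+1}$ to $v_{j+1}$ is made of the former arcs $[a_{j+1};a_j)$ and $(v_j;v_{j+1}]$. It contains no level of the link diagram, so the next collapse does not change that diagram. Only the first collapse requires exchange moves.
\end{proof}

Once the spanning diagram is small, we can afford to remove its rectangles one or two at a time. This is Dynnikov's argument~\cite{dyn} in the language of rectangles; for the deletion of a rectangle at the boundary compare~\cite[Section~7]{dp20}.

\begin{lemm}\label{slow}
If $\Pi$ spans~$R$, then $R$ can be transformed into a trivial diagram by at most $n^2|\Pi|$ exchange moves and destabilizations.
\end{lemm}

\begin{proof}
Suppose first that each disc is a single rectangle. No rectangle contains a vertex of another, so each can be shrunk towards one of its corners by at most $2n$ exchange moves. Doing this for the rectangles in turn gives a trivial diagram after at most $n^2$ moves.

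Now let $D$ be a disc of~$\Pi$ with more than one rectangle. It suffices to decrease~$|\Pi|$ at the cost of at most $n^2$ moves. Call a subdisc of~$D$ \emph{outer} if it is cut off by a path of one or two $1$-cells that meets~$\partial D$ at its ends only. Let $\Delta$ be an outer disc with the fewest rectangles, or put $\Delta=D$ if there is none. Apply~\eqref{euler} to~$\Delta$. The levels of the cutting path contribute at most~$3$. So some other level of~$\Delta$, say a meridian~$\theta_2$, contributes a positive amount. All its rectangles lie in~$\Delta$.

\medskip\noindent\emph{Case 1}: $\theta_2$ is a boundary level of valence one.

Let $r$ be its rectangle, and let $\theta_1$ be the other meridian of~$r$. Since $r$ contains no vertices of~$R$ except at its corners, exchange moves bring the edge on~$\theta_2$ next to~$\theta_1$. If $\theta_1$ is interior, then $\Pi\setminus\{r\}$ spans the resulting diagram. If exactly one corner of~$r$ on~$\theta_1$ is free, the same is true after a merging. At most $2n\leqslant n^2$ moves are used.

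These are the only possibilities. The two corners on~$\theta_1$ are not both free, as $D\ne r$. If neither is free and $\theta_1$ is a boundary level, then all four levels of~$r$ lie in the connected set $\Delta\cap\partial D$. One of the two $1$-cells of~$r$ at~$\theta_1$ then cuts off an outer disc that lies in~$\Delta$ and does not contain~$r$. This contradicts the choice of~$\Delta$.

\medskip\noindent\emph{Case 2}: $\theta_2$ is an interior level of valence two.

We use the notation of Lemma~\ref{collapse}. If $\theta_1$ or $\theta_3$ is interior, we apply part~(i) of that lemma. Otherwise $\theta_1$ and $\theta_3$ are joined by an arc $\alpha\subset\Delta\cap\partial D$. One of the two paths $\theta_1,\varphi_i,\theta_3$ separates the quadrilateral $r_1\cup r_2$ from~$\alpha$. If this path were different from~$\alpha$, then the path or one of its $1$-cells would cut off an outer disc properly contained in~$\Delta$. So the corners $(\theta_1,\varphi_i)$ and $(\theta_3,\varphi_i)$ are free. If this holds for just one~$i$, we apply part~(ii), using at most $n^2/4+n\leqslant n^2$ moves. If it holds for both, then $D=r_1\cup r_2$, and Case~1 applies to~$\theta_1$.
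\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $N(R)$ be the number of rectangles in an optimal diagram spanning~$R$. If $N(R)>\Lambda$, then, by Lemmas~\ref{many} and~\ref{fast}, at most $n^2/4$ exchange moves produce a diagram~$R'$ with
$$N(R')\leqslant(1-2/\Lambda)\,N(R).$$
We repeat this step, choosing a new optimal spanning diagram each time. Initially $\ln N(R)\leqslant T$ by Lemma~\ref{exp}. So after at most $\Lambda T/2$ steps we have $N\leqslant\Lambda$. Lemma~\ref{slow} then completes the simplification. The total number of moves is at most
$$\frac{\Lambda Tn^2}8+\Lambda n^2\leqslant\frac{\Lambda Tn^2}4=5\cdot10^6\cdot16^4\,n^{10}<(15n)^{10}.\qedhere$$
\end{proof}

\section{Closed braids and Legendrian unknots}\label{appl}

An \emph{exchange move} of braids on $b$ strands replaces $\beta_1\sigma_{b-1}\beta_2\sigma_{b-1}^{-1}$ by $\beta_1\sigma_{b-1}^{-1}\beta_2\sigma_{b-1}$ or conversely, and a \emph{destabilization} replaces $\beta_1\sigma_{b-1}^{\pm1}$ by $\beta_1\in B_{b-1}$. Here $\beta_1,\beta_2\in B_{b-1}$. Without the bound, the next statement is due to Birman and Menasco~\cite{bm}, and its relation to monotonic simplification is explained in~\cite{dyn}.

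\begin{theo}
Let a braid on $b$ strands be given by a word of length~$c$, and let its closure be a trivial link. Then it can be transformed into an identity braid by conjugations and at most $(15(c+2b))^{10}$ exchange moves and destabilizations.
\end{theo}

\begin{proof}
An oriented rectangular diagram defines a closed braid as follows. Each horizontal edge is drawn in the direction of growing~$\theta$. Each vertical edge is drawn so as to avoid $\varphi=0$, and is viewed as a jump of one strand in front of the others. An exchange move of the diagram changes this braid by conjugations and at most one exchange move. A destabilization of the diagram changes it by conjugations and at most one destabilization; see~\cite{nt}. A trivial diagram defines an identity braid.

The given braid is defined by a diagram of size $c+2b$. Indeed, use $b$ small jumps to leave the initial longitudes, one jump for each letter, and $b$ jumps without crossings to return to the initial longitudes. It remains to apply Theorem~\ref{main}.
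\end{proof}

Eliashberg and Fraser~\cite{ef} proved that a Legendrian unknot is determined by its Thurston--Bennequin and rotation numbers. The following is a quantitative form of their theorem.

\begin{theo}
Let two oriented fronts, each with at most $c$ crossings and cusps in total, represent Legendrian unknots with equal Thurston--Bennequin numbers and equal rotation numbers. Then they are related by $O(c^{13})$ Legendrian Reidemeister moves, through fronts with $O(c^2)$ crossings and cusps.
\end{theo}

\begin{proof}
A rectangular diagram drawn in a square gives a front after a rotation by $\pi/4$, each corner being smoothed or made into a cusp. Every front with $c$ crossings and cusps arises from a diagram of size~$c$: scan it from left to right and use one vertical edge for each crossing and each cusp.

We recall from~\cite[Section~4]{ost} how the moves act on the front, and count the Reidemeister moves. An exchange move inside the square slides one edge past its neighbor, which takes $O(c)$ Legendrian Reidemeister moves. A destabilization inside the square is local. It amounts to $O(1)$ such moves and, for two of the four oriented types, the removal of a zigzag. A cyclic permutation of the edges is a composition of $O(c)$ exchange moves inside the square and $O(1)$ stabilizations and destabilizations of the types that preserve the Legendrian knot. Any move on the torus can be performed inside the square after at most two cyclic permutations.

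By Theorem~\ref{main}, each of our fronts can therefore be reduced to the front with two cusps and no crossings by $O(c^{12})$ Legendrian Reidemeister moves and fewer than $c$ removals of zigzags. All the fronts on the way have $O(c^2)$ crossings and cusps.

Instead of removing a zigzag, make it very small and keep it. A small zigzag can be moved past a crossing, a cusp, or another zigzag by a local Legendrian isotopy~\cite{ft}, hence by $O(1)$ moves. So $O(c)$ additional moves before each Reidemeister move suffice to clear the zigzags out of its way. After $O(c^{13})$ moves we arrive at the two-cusp front carrying fewer than $c$ zigzags. The numbers of positive and negative zigzags are determined by the Thurston--Bennequin and rotation numbers. Another $O(c^2)$ moves arrange them in a standard order.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ben} D.~Bennequin. Entrelacements et \'equations de Pfaff. \emph{Ast\'erisque} \textbf{107--108} (1983), 87--161.

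\bibitem{bm} J.~Birman, W.~Menasco. Studying links via closed braids~V: the unlink. \emph{Trans. Amer. Math. Soc.} \textbf{329} (1992), 585--606.

\bibitem{crs} A.~Christian, J.~Rea, M.~Stark. Size-preserving Cromwell equivalence for unknotted grid diagrams. Preprint, arXiv:2611.33834.

\bibitem{cro} P.~Cromwell. Embedding knots and links in an open book~I: basic properties. \emph{Topology Appl.} \textbf{64} (1995), 37--58.

\bibitem{dyn} I.~Dynnikov. Arc-presentations of links: monotonic simplification. \emph{Fund. Math.} \textbf{190} (2006), 29--76.

\bibitem{dp17} I.~Dynnikov, M.~Prasolov. Rectangular diagrams of surfaces: representability. \emph{Sb. Math.} \textbf{208} (2017), 791--841.

\bibitem{dp21} I.~Dynnikov, M.~Prasolov. Rectangular diagrams of surfaces: distinguishing Legendrian knots. \emph{J. Topol.} \textbf{14} (2021), 701--860.

\bibitem{dp20} I.~Dynnikov, M.~Prasolov. Rectangular diagrams of surfaces: the basic moves. \emph{Proc. Int. Geom. Cent.} \textbf{13} (2020), no.~4, 50--88.

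\bibitem{ef} Y.~Eliashberg, M.~Fraser. Topologically trivial Legendrian knots. \emph{J. Symplectic Geom.} \textbf{7} (2009), 77--127.

\bibitem{ft} D.~Fuchs, S.~Tabachnikov. Invariants of Legendrian and transverse knots in the standard contact space. \emph{Topology} \textbf{36} (1997), 1025--1053.

\bibitem{hlp} J.~Hass, J.~Lagarias, N.~Pippenger. The computational complexity of knot and link problems. \emph{J. ACM} \textbf{46} (1999), 185--211.

\bibitem{hk} C.-S.~Hsueh, M.~Kegel. Monotone simplification of grid diagrams. Preprint, arXiv:2612.09626.

\bibitem{jt} W.~Jaco, J.~Tollefson. Algorithms for the complete decomposition of a closed $3$-manifold. \emph{Illinois J. Math.} \textbf{39} (1995), 358--406.

\bibitem{lac} M.~Lackenby. A polynomial upper bound on Reidemeister moves. \emph{Ann. of Math.} \textbf{182} (2015), 491--564.

\bibitem{lac26} M.~Lackenby. A polynomial upper bound on Reidemeister moves for each link type. Preprint, arXiv:2602.09923.

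\bibitem{nt} L.~Ng, D.~Thurston. Grid diagrams, braids, and contact geometry. \emph{Proceedings of G\"okova Geometry-Topology Conference 2008}, 120--136.

\bibitem{ost} P.~Ozsv\'ath, Z.~Szab\'o, D.~Thurston. Legendrian knots, transverse knots and combinatorial Floer homology. \emph{Geom. Topol.} \textbf{12} (2008), 941--980.

\end{thebibliography}

\end{document}
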